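\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[T1]{fontenc}

\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\N{\mathbf{N}}
\def\P{\mathbf{P}}
\def\f{\mathbf{f}}
\def\e{\varepsilon}
\def\om{\omega}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\htop{h_{\mathrm{top}}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}

\begin{document}

\title{Entropy of random birational maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gromov--Yomdin formula for random walks on the plane Cremona group. For every finitely supported non-elementary law, the topological entropy of a random composition is almost surely the exponential growth rate of its degree. This number is also the supremum of the fiber entropies of invariant measures. No genericity, stability or arithmetic assumption is made on the generators.

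Independence matters: we give an ergodic stationary sequence of polynomial automorphisms of $\C^2$, taking four values, whose degrees grow exponentially and whose invariant measures all have zero fiber entropy.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this article is the entropy of a composition of birational maps of the complex projective plane, drawn independently from a finite set. By theorems of Gromov \cite{gromov} and Yomdin \cite{yomdin}, the entropy of a holomorphic self-map of a compact K\"ahler manifold is determined by the growth of its degrees. How much of this survives in the presence of indeterminacy is a long-standing question, see \cite{friedland}. We answer it for non-elementary random walks on the Cremona group. We first fix the setting.

\medskip

The group $\Bir(\P^2)$ acts isometrically on an infinite dimensional hyperbolic space, with a base point $o$ such that $\cosh d(o,go)=\deg g$ \cite{cantat}. Let $\nu$ be a finitely supported probability measure on $\Bir(\P^2)$. We assume that $\nu$ is \emph{non-elementary}: the semigroup generated by its support contains two loxodromic isometries with no common fixed point at infinity. Let $\f=(f_k)_{k\in\Z}$ be a sequence with law $\nu^\Z$, and let $\sigma$ be the shift. For $a\le b$ put
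$$
f_{a,b}=f_{b-1}\circ\cdots\circ f_a,\qquad f_{b,a}=f_{a,b}^{-1}.
$$
Maher and Tiozzo \cite{mt1,mt2} proved that the almost sure limit
$$
\ell=\lim_{n\to\infty}\frac1n\log\deg f_{0,n}
$$
is positive.

Consider the points $x$ whose orbit $x_0=x$, $x_{k+1}=f_k(x_k)$ never meets a point of indeterminacy. Two of them are \emph{$(n,\rho)$-separated} if their orbits are more than $\rho$ apart at some time $0\le k\le n$. If $s_n(\f,\rho)$ is the largest size of an $(n,\rho)$-separated set, the (fiber) topological entropy is
$$
\htop(\f)=\sup_{\rho>0}\ \limsup_{n\to\infty}\frac1n\log s_n(\f,\rho).
$$
The problem is to decide whether $\htop(\f)=\ell$. Gromov's argument gives $\htop(\f)\le\ell$, so the issue is the lower bound.

For random \emph{automorphisms} of a compact surface, the lower bound follows from the work of Kifer and Yomdin \cite{ky}. In that case Cohen \cite{cohen}, using the currents of Cantat and Dujardin \cite{cd}, has shown that there is a unique measure of maximal entropy. For a \emph{single} map with indeterminacy, the formula was proved for H\'enon maps in \cite{smillie}, under energy conditions on an algebraically stable model in \cite{bd,dujardin,ddg3}, and for a class of toric maps in \cite{dr}. For random birational maps, the closest results are those of Nerri\`ere. He constructs Green currents when the generators are generic \cite{n2}, and Green functions for purely loxodromic groups of polynomial automorphisms \cite{n1}. To our knowledge, even the positivity of $\htop(\f)$ was open in general.

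There are three obstacles.
\begin{itemize}
\item[-] A group usually has no algebraically stable model.
\item[-] The walk may backtrack for arbitrarily long times. The orbits that matter can then come extremely close to the points of indeterminacy.
\item[-] A word of large degree may be extremely close, outside a thin set, to a map of small degree. When the coefficients of the generators are Liouville numbers, there is no useful bound on this closeness in terms of the length of the word.
\end{itemize}

\medskip
\begin{center}$\diamond$\end{center}
\medskip

Our main result is the following.

\begin{theo}\label{theo:top}
Let $\nu$ be a finitely supported non-elementary probability measure on $\Bir(\P^2)$. Then $\htop(\f)=\ell$ for $\nu^\Z$-almost every $\f$.
\end{theo}

Topological entropy could a priori be concentrated along the exceptional curves. This is not the case. By an \emph{invariant measure} we mean a probability measure which projects to the law of $\f$, does not charge the indeterminacy set of the skew product $(\f,x)\mapsto(\sigma\f,f_0(x))$, and is invariant under it. Its \emph{fiber entropy} is its entropy relative to the base.

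\begin{theo}\label{theo:measure}
Under the same assumption, $\ell$ is the supremum of the fiber entropies of invariant measures. Given a curve $\mathcal C\subset\P^2$, the supremum is unchanged if we require that almost surely $x\notin\mathcal C$ and $f_0$ is a local isomorphism at $x$.
\end{theo}

We do not address whether the supremum is attained. For automorphisms of compact surfaces, the arguments of Gromov and Yomdin use only that $\f$ is stationary. Here this is not enough, because of the third obstacle.

\begin{theo}\label{theo:example}
There are a H\'enon map $H$, a rotation $R$ of $\C^2$, and an ergodic stationary sequence with values in $\{H^{\pm1},R^{\pm1}\}$, such that $\ell>0$ and every invariant measure has zero fiber entropy.
\end{theo}

Theorems \ref{theo:top} and \ref{theo:measure} do apply to independent compositions of the same four maps.

\medskip

The proof makes no use of Green currents. We follow the images of one line, and at selected times we cut off the part which comes too close to the critical set. The cost of a cut-off is measured by its Dirichlet energy. An effective form of Xie's recursive inequality \cite{xie} shows that the remaining area keeps growing, unless it concentrates near a curve of moderate degree. We rule this out by showing that the area could not have grown so fast near such a curve. To handle Liouville phenomena, we compare the generators at each scale with a nearby specialization in which all near relations are exact. Independence provides estimates on degrees which are uniform in the specialization.

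\medskip
\begin{center}$\diamond$\end{center}
\medskip

Sections \ref{sec:energy} and \ref{sec:special} contain no dynamics: they treat cut-off functions and specializations. In \S\ref{sec:walk} we study the random walk and choose our scales. The main estimate, on the growth of area, is proved in \S\ref{sec:growth}. Theorems \ref{theo:top} and \ref{theo:measure} are deduced in \S\ref{sec:entropy}. Section \ref{sec:examples} gives examples, including that of Theorem \ref{theo:example}.

\section{Energy of cut-off functions}\label{sec:energy}

Points of $\P^2$ are represented by unit vectors, with coordinates $X_0,X_1,X_2$, and $\dist(x,y)=\norm{x\wedge y}$. The Fubini--Study form $\om=dd^c\log\norm{\cdot}$ gives area $1$ to lines. If $P\ne0$ is a form (a homogeneous polynomial), or a vector of forms of the same degree, we set
$$
u_P(x)=\log\norm{P(x)}-\log\max_{\norm y=1}\norm{P(y)}\le0 .
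$$
Off the zeros of $P$ we have $dd^cu_P=[P]^*\om-(\deg P)\,\om$, where the first term vanishes if $P$ is scalar. Note that $u_{PQ}\ge u_P+u_Q$, and that $\log\dist(\cdot,z)=u_P$ for a pair $P$ of linear forms.

Let $L$ be a compact Riemann surface. A \emph{weight} is a Lipschitz function $\varphi\ge0$ on $L$, and its \emph{energy} is $\E(\varphi)=\int d\varphi\wedge d^c\varphi$. For $u\le0$ and $M>0$ put
$$
\chi_M(u)=(1+u/M)_+,\qquad \chi^*_M(u)=(1-2\chi_M(u))_+ .
$$
Thus $\chi_M^*(u)$ equals $1$ on $\{u\le-M\}$ and $0$ on $\{u\ge-M/2\}$. The next lemma is a Caccioppoli inequality. Similar integrations by parts underlie the weighted energies of \cite{gz,ddg2}.

\begin{lem}\label{lem:energy}
Let $\varphi$ be a weight. Near $\supp\varphi$, let $\alpha,\beta\ge0$ be smooth $(1,1)$ forms, and let $u\le0$ be smooth except for finitely many logarithmic poles. Assume $dd^cu\ge\alpha-\beta$ off the poles. Then, with $\chi=\chi_M(u)$,
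\begin{align}
\int\varphi^2\chi^2\alpha&\le\int\varphi^2\chi^2\beta+\frac M2\,\E(\varphi),\label{E1}\\
\int_{\{u\ge-M\}}\varphi^2\alpha&\le4\int\varphi^2\beta+4M\,\E(\varphi),\label{E2}\\
\E(\varphi\chi)&\le\E(\varphi)+\frac1M\int\varphi^2\chi\beta,\label{E3}\\
\E(\varphi\chi_M^*(u))&\le10\,\E(\varphi)+\frac8M\int\varphi^2\beta.\label{E4}
\end{align}
\end{lem}

\begin{proof}
The function $\chi$ vanishes near the poles. By Stokes' theorem and the Cauchy--Schwarz inequality,
$$
\int\varphi^2\chi^2dd^cu=-2\int\varphi\chi^2d\varphi\wedge d^cu-\frac2M\int\varphi^2\chi\,du\wedge d^cu\le\frac M2\int\chi^3d\varphi\wedge d^c\varphi .
$$
This gives \eqref{E1}. Applying it with $2M$ gives \eqref{E2}. Next, \eqref{E3} follows from
$$
\E(\varphi\chi)=\int\chi^2d\varphi\wedge d^c\varphi+\int d(\varphi^2\chi)\wedge d^c\chi
=\int\chi^2d\varphi\wedge d^c\varphi-\frac1M\int\varphi^2\chi\,dd^cu .
$$
Finally $\varphi\chi^*_M(u)=(\varphi-2\varphi\chi)_+$ has energy at most $2\E(\varphi)+8\E(\varphi\chi)$.
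\end{proof}

\begin{lem}\label{lem:ball}
Let $x:L\to\P^2$ be holomorphic, and let $B$ be a ball of radius $\rho\le1/2$. Then, with an absolute constant $C$,
$$
\int_{x^{-1}(B)}\varphi^2x^*\om\le C\rho\Big(\int\varphi^2x^*\om+\E(\varphi)\Big).
$$
\end{lem}

\begin{proof}
We may center $B$ at $[1:0:0]$. Let $A=\mathrm{diag}(\rho,1,1)$. Then $\om\le C\rho^2A^*\om$ on $B$. Apply \eqref{E2} to $u=\log\norm{Ax}\ge\log\rho$.
\end{proof}

\section{Specializations}\label{sec:special}

\subsection{Gaps between small values}

Fix $t\in\C^\tau$ and $\kappa\ge1$. Let $V$ be the common zero set of the integer polynomials which vanish at $t$. The \emph{size} of an integer polynomial is the larger of its degree and the logarithm of the sum of the moduli of its coefficients.

\begin{defi}
Let $m\ge1$ be an integer and $T\ge\kappa m$. An $(m,T)$-specialization of $t$ is a point $t'\in V$ such that
\begin{itemize}
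\item[-] $|t-t'|\le\exp(-e^{T+\kappa m})$;
\item[-] every integer polynomial $Q$ of size at most $e^{\kappa m}$ satisfies either $Q(t')=0$ or $\big|\log|Q(t')|\big|\le e^{T-\kappa m}$.
\end{itemize}
We let $\mathcal B_m$ be the set of $T\ge0$ for which there is no such point. It includes $[0,\kappa m)$.
\end{defi}

\begin{pro}\label{pro:gap}
There is $A=A(t,\kappa)$ such that each $\mathcal B_m$ is contained in a union of $\tau+1$ intervals of length $Am$.
\end{pro}

The argument is of a kind familiar in transcendence theory. We use Brownawell's inequality \cite{brownawell}, as stated in the introduction of \cite{amoroso}. If integer polynomials $Q_i$ in $\tau$ variables have degree at most $D$, coefficients of modulus at most $h$, and common zero set $Z$, then
\begin{equation}\label{eq:brown}
\min(1,\dist(t,Z))^{(\tau+1)^2}\le C^D\big(h\max(1,|t|)^2\big)^{(\tau+1)^2}\max_i|Q_i(t)|^{1/D^\tau},
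\end{equation}
where $C$ depends only on $\tau$.

\begin{proof}
Put $D=e^{\kappa m}$. If $Q$ has size at most $D$ and $0<|Q(t)|<1/e$, we call $\log\log(1/|Q(t)|)$ a \emph{level}. We claim that for $A_1$ large there are no polynomials $Q_0,\dots,Q_\tau$ with levels $T_0\ge A_1m$ and $T_i\ge T_{i-1}+A_1m$.

Suppose there are. Choose $n=D^{O(1)}$ with $n^{\tau+1}>((\tau+1)nD+1)^\tau$. The products $Q^a=\prod Q_i^{a_i}$, $0\le a_i<n$, are linearly dependent. By Cramer's rule there is a non-trivial integer relation $\sum c_aQ^a=0$ with $\log\sum|c_a|\le D^{O(1)}$. Among the indices with $c_a\ne0$, let $a$ be the one for which $(a_\tau,\dots,a_0)$ is lexicographically least. Let $b$ be another one, and $i$ the last place where they differ. Then
$$
\log|Q^b(t)/Q^a(t)|\le-e^{T_i}+n\sum_{k<i}e^{T_k}\le-e^{A_1m}/2 .
$$
For $A_1$ large, the term $c_aQ^a(t)$ exceeds all the others together. This proves the claim. Hence the levels lie in the union of $[0,A_1m]$ and $\tau$ other intervals of length $A_1m$.

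Let $T\ge0$ be at distance more than $A_2m$ from these intervals, with $A_2$ large. Consider the polynomials of size at most $D$ with $|Q(t)|\le\exp(-e^T)$, together with a fixed finite system of equations for $V$. They all satisfy $|Q(t)|\le\exp(-e^{T+A_2m})$. By \eqref{eq:brown}, they have a common zero $t'$ with $|t-t'|\le\exp(-e^{T+\kappa m})$. Any other $Q$ of size at most $D$ has $|Q(t)|\ge\exp(-e^{T-A_2m})$. Since $Q$ and its gradient are bounded by $\exp(D^{O(1)})$ near $t$, the required bounds on $|Q(t')|$ follow.
\end{proof}

\subsection{Tame polynomials}\label{subs:tame}

Let $t'$ be an $(m,T)$-specialization, and put $M=e^T\ge e^{\kappa m}$.

\medskip
\noindent{\bf Convention.} {\it From now on the constants in $O(m)$ do not depend on $\kappa$, $m$ or $T$. Only finitely many of them occur in the paper, and $\kappa$ is taken much larger than all of them. The letter $N$ denotes a quantity of the form $Me^{-\kappa m+O(m)}$, which may increase from one occurrence to the next.}
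\medskip

We also put
$$
M'=Me^{-m},\qquad M''=Me^{-\kappa m/2}.
$$
Each of $N$, $M''$, $M'$ remains much smaller than the next after multiplication by $e^{O(m)}$.

A number is \emph{tame} if it is the value at $t'$ of an integer polynomial of size $e^{O(m)}$. A polynomial in a bounded number of variables is \emph{tame} if it has degree $e^{O(m)}$ and tame coefficients. We use the following facts freely.
\begin{itemize}
\item[-] A non-zero tame number has modulus in $[e^{-N},e^N]$. So $\big|u_P-\log\norm P\big|\le N$ for a non-zero tame form $P$.
\item[-] Sums and products of $e^{O(m)}$ tame polynomials are tame. So are compositions of tame polynomials, and derivatives of order $e^{O(m)}$.
\item[-] By Cramer's rule, a homogeneous linear system with tame coefficients and $e^{O(m)}$ unknowns has a basis of tame solutions. For instance, if $p\ne0$ and $P$ are tame and $p$ divides $P$, then $cP=pB$ with $c\neq0$ and $B$ tame.
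\end{itemize}

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item If $e^{O(m)}$ tame forms in two or three variables have no common zero on the unit sphere, then their largest modulus is at least $e^{-N}$ there.
\item If $p,R$ are coprime tame forms on $\C^3$, then $\{u_p<-M'',\,u_R<-M''\}$ is covered by $e^{O(m)}$ balls of radius $\exp(-e^m)$.
\item Let $p$ be an irreducible factor of a non-zero tame form on $\C^3$. One can adjoin a coordinate $\zeta$ to $t'$ so that a scalar multiple of $p$ becomes tame, and all the preceding facts remain true.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $D$ be three times the largest degree of the forms $P_k$. By Macaulay's theorem, $X_i^D$ lies in their ideal. Hence $cX_i^D=\sum A_kP_k$ with $c\ne0$ and $A_k$ tame. Evaluate on the sphere.

(2) Work in the region $X_0=1$, $|X_1|,|X_2|\le1$. Elimination gives non-zero polynomials $r_i(X_i)=A_ip+B_iR$, $i=1,2$, with $A_i,B_i$ tame. On our set $|r_i(X_i)|\le e^{N-M''}$, while the leading coefficient of $r_i$ has modulus at least $e^{-N}$. So $X_i$ is within $\exp(-M''/(2\deg r_i))$ of a root of $r_i$. Now use $M''\ge e^{\kappa m/2}$.

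(3) The case $p=X_0$ is trivial. Otherwise, use affine coordinates $(x,y)$ such that $p$ involves $y$. Differentiating the given polynomial in $y$, we get a tame $s$ which is divisible by $p$ exactly once. Then $s_y$ vanishes at only $e^{O(m)}$ points of $\{p=0\}$. Hence there are an integer $a=e^{O(m)}$ and a number $\zeta$ with $p(a,\zeta)=0$ and $s_y(a,\zeta)\ne0$.

Let $\partial=s_y\partial_x-s_x\partial_y$. By B\'ezout's theorem, $p$ is up to a scalar the only polynomial of degree at most $\deg p$ with $\partial^ip(a,\zeta)=0$ for $0\le i\le(\deg p)^2$. This linear system is tame over $(t',\zeta)$. Finally, a number $Q(t',\zeta)$ which is tame over $(t',\zeta)$ is a root of $\mathrm{Res}_y(s(a,y),W-Q(t',y))$. This is a non-zero polynomial in $W$ which is tame over $t'$, so its non-zero roots have modulus in $[e^{-N},e^N]$.
\end{proof}

\section{The random walk}\label{sec:walk}

\subsection{Parameters and depth}

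We return to the measure $\nu$, and fix a non-empty curve $\mathcal C$. Let $\Lambda\ge2$ bound the degrees of the elements of $\supp\nu$. For each such $g$, choose homogeneous lifts $F_g$, $F_g^-$ of $g$, $g^{-1}$. Then $F_g^-\circ F_g$ is the identity multiplied by a form. Let $h_g$ be the product of this form with an equation of $\mathcal C$. We normalize the lifts and the equation to have norm at most $1$ on the unit sphere. The \emph{depth} of $x$ for $g$ is
$$
\delta(g,x)=-\log|h_g(x)|\in[0,+\infty].
$$
If it is finite, then $x\notin\mathcal C$ and $g$ is a local isomorphism at $x$. Moreover
\begin{equation}\label{eq:depth}
\norm{F_g(x)}\ge e^{-\delta(g,x)},\qquad \norm{F_g^-(g(x))}\ge e^{-\delta(g,x)}.
\end{equation}

Let $t$ be the list of coefficients of all $F_g,F_g^-,h_g$. Each $t'\in V$ near $t$ defines birational maps $g^{t'}$, with inverses given by the corresponding $F_g^-$. We write $f^{t'}_{a,b}$ for their compositions.

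If $\Phi$ is a composition of lifts, a lift of the same map without common factor is a non-zero solution $G$ of least degree of the linear system $G\wedge\Phi=0$. This has two consequences. First, words of length $O(m)$ have tame lifts without common factor. Second, \emph{a given word has the same degree at $t$ and at all $t'\in V$ close enough to $t$}, since the same minors vanish at $t$ and at $t'$.

\begin{lem}\label{lem:shadow}
There is a constant $C$ with the following property. Let $x_a,\dots,x_b$ be an orbit with $\delta(f_k,x_k)\le\Delta$ for $a\le k<b$, where $\Delta\geq 1$. Assume $t'\in V$ and $|t-t'|\le e^{-C(b-a)\Delta}$. Then for $k,l\in[a,b]$ the map $f^{t'}_{k,l}$ is holomorphic at $x_k$, and its $1$-jet there differs from that of $f_{k,l}$ by at most $|t-t'|^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{eq:depth}, each forward or backward step is holomorphic in the parameter and the point on a ball of radius $e^{-C'\Delta}$, with derivative at most $e^{C'\Delta}$. So in local charts the composition is holomorphic and bounded on a ball of radius $e^{-C''(b-a)\Delta}$. Apply the Cauchy estimates.
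\end{proof}

\subsection{Uniform large deviations}

The next lemma is close to known results on the continuity of the drift, see \cite{gouezel}. We give a proof because here the isometries vary, rather than their probabilities.

\begin{lem}\label{lem:ld}
For every $\eta>0$ there are $C,c_0>0$ such that, for all $t'\in V$ close enough to $t$ and all $0\le n\le n'$,
$$
\Prob\big(|\log\deg f^{t'}_{0,n}-\ell n|>\eta n'\big)\le Ce^{-c_0n'}.
$$
\end{lem}

\begin{proof}
Write $|g|=\log\deg g$. The four point inequality in hyperbolic space gives, for all birational maps $g,\tilde g,w$,
\begin{equation}\label{eq:four}
|\tilde gg^{-1}|+|w|\le\max(|gw|+|\tilde g|,\,|\tilde gw|+|g|)+C_0 .
\end{equation}
Let $g,\tilde g$ be independent copies of $f_{0,k}$. By \cite[Theorem 1.1]{mt1} (see \cite{mt2} for the Cremona group), $g^{-1}o$ converges almost surely to the boundary as $k\to\infty$, and the law of the limit has no atoms. So $|g|+|\tilde g|-|\tilde gg^{-1}|$ is almost surely bounded. Given $\eta_1>0$, we can therefore fix $k\ge C_0/\eta_1$ such that $\mathbf E|g|\le(\ell+\eta_1)k$ and, with probability at least $1-\eta_1^2$,
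$$
|g|,|\tilde g|\le(\ell+\eta_1)k,\qquad|\tilde gg^{-1}|\ge(2\ell-\eta_1)k .
$$
These statements involve finitely many words, so they hold at all $t'\in V$ near $t$.

Fix $w$. On the above event, \eqref{eq:four} shows that $|gw|-|w|$ or $|\tilde gw|-|w|$ is at least $(\ell-3\eta_1)k$. By independence,
$$
\Prob\big(|gw|-|w|<(\ell-3\eta_1)k\big)\le\eta_1 .
$$
Also $-k\log\Lambda\le|gw|-|w|\le|g|$. So for $\eta_1$ small, the sequence $i\mapsto|f^{t'}_{0,ik}|$ has bounded increments whose conditional expectations are within $\eta k/2$ of $\ell k$. We conclude by Azuma's inequality.
\end{proof}

\subsection{Choice of scales}\label{subs:scales}

Fix $0<\e<\min(\ell,1)/20$ and an integer $r$ with
\begin{equation}\label{eq:r}
\ell r/4\ge7\log\Lambda+13,
\end{equation}
and put $c=\e/(10r)$. The constants in $O(m)$ may depend on these data. We then choose $\kappa$ as in \S\ref{subs:tame}, next a large integer $m_*$, and last a large number $T_*$.

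Let $\mu(T)$ be the largest $m\ge0$ such that $T\notin\mathcal B_1\cup\dots\cup\mathcal B_m$. By Proposition \ref{pro:gap}, $\mu(T)\to\infty$ as $T\to\infty$, so we may assume $\mu\ge m_*$ on $[T_*,\infty)$. For $T\ge T_*$ put
$$
m(T)=\Big\lfloor\min\Big(m_*+T-T_*,\ \inf_{T'\ge T_*}\big(\mu(T')+|T-T'|\big)\Big)\Big\rfloor .
$$
Then $m(T_*)=m_*\le m(T)\le\mu(T)$ and $|m(T)-m(T')|\le|T-T'|+1$. If $m(T)\le m$, then $T$ is within $m+1$ of $\{T_*\}\cup\mathcal B_1\cup\dots\cup\mathcal B_{m+1}$. Hence
\begin{equation}\label{eq:count}
\#\{i\in\N:\ m(T_*+ci)\le m\}\le A'm^2,
\end{equation}
where $A'$ does not depend on $m_*$ or $T_*$.

For each $T\in T_*+c\N$, fix an $(m(T),T)$-specialization $t(T)$. We say that a time $k$ is \emph{$T$-good} if
$$
\big|\log\deg f^{t(T)}_{a,b}-\ell(b-a)\big|\le\e\,m(T)\quad\text{whenever}\quad k-2r\,m(T)\le a\le b\le k+2r\,m(T).
$$
By Lemma \ref{lem:ld}, this fails with probability at most $Ce^{-c_1m(T)}$, where $C,c_1>0$ do not depend on $m_*$ or $T_*$.

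\begin{pro}\label{pro:profile}
There is a sequence $T_k(\f)=T_0(\sigma^k\f)$ with values in $T_*+c\N$, such that $\mathbf E\,T_0<\infty$ and almost surely
\begin{itemize}
\item[-] every $k$ is $T_k$-good, and $|T_{k+1}-T_k|\le c$;
\item[-] the set of $k$ with $T_k=T_*$ is unbounded in both directions.
\end{itemize}
\end{pro}

\begin{proof}
Let $\mathcal A(k,i)$ be the event that $k+i$ is not $(T_*+c|i|)$-good. Call $k$ an \emph{anchor} if no $\mathcal A(k,i)$, $i\in\Z$, occurs. By \eqref{eq:count},
\begin{equation}\label{eq:tail}
\sum_{i\,:\,m(T_*+c|i|)\ge m}\Prob\,\mathcal A(k,i)\le C'e^{-c_1m/2}.
\end{equation}
Since $m_*$ is large, $k$ is an anchor with probability at least $1/2$. Let $T_k$ be $T_*$ plus $c$ times the distance from $k$ to the nearest anchor. Only the integrability of $T_0$ needs a proof.

Let $n$ be large, and let $I$ be the set of $i$ with $m(T_*+c|i|)<n^{1/10}$. By \eqref{eq:count}, the event $\bigcup_{i\in I}\mathcal A(k,i)$ depends only on the $f_l$ with $l\in k+W$, where $W\subset\Z$ has at most $Cn^{3/10}$ elements. Choosing them one at a time, we find $\lfloor n^{1/3}\rfloor$ integers $k\in[0,n]$ for which the sets $k+W$ are disjoint. The corresponding events are independent, and each has probability at most $1/2$. We bound the events with $i\notin I$ by \eqref{eq:tail}. Thus $[0,n]$ contains no anchor with probability at most
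$$
2^{-\lfloor n^{1/3}\rfloor}+C'n\exp(-c_1n^{1/10}/2),
$$
which is summable in $n$.
\end{proof}

\section{Growth of area}\label{sec:growth}

Consider the compact sets
$$
\K^n(\f)=\{x\in\P^2:\ \delta(f_k,x_k)\le e^{2T_k}\ \text{ for }0\le k<n\}.
$$
In this section we fix $\f$ as in Proposition \ref{pro:profile}, with $T_0=T_*$. Put $n_{-1}=-m_*$, $n_0=0$, and for $j\ge0$
$$
m_j=m(T_{n_j}),\qquad n_{j+1}=n_j+m_j,\qquad M_j=e^{T_{n_j}},\qquad t_j=t(T_{n_j}).
$$
We have $|m_{j+1}-m_j|\le cm_j+1\le2cm_j$. So for $i,j\ge0$ with $|i-j|\le r$,
\begin{equation}\label{eq:slow}
m_j/2\le m_i\le2m_j,\qquad e^{-\e m_j}\le M_i/M_j\le e^{\e m_j}.
\end{equation}

Let $L\subset\P^2$ be a line. We always take it \emph{generic}, in the sense that it is not mapped into any of the countably many curves which occur below. None of these curves depends on $L$. We view $x_k$ as a holomorphic map $L\to\P^2$, and write $\om_k=x_k^*\om$.

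\begin{thm}\label{thm:growth}
There is a generic line $L$ such that for all $j\ge0$
$$
\int_{L\cap\K^{n_j}(\f)}\om_{n_j}\ge e^{(\ell-5\e)n_j}.
$$
\end{thm}

When $j$ is fixed we write $n,m,M,t'$ for $n_j,m_j,M_j,t_j$, and we use the language of \S\ref{subs:tame}. Recall that $m\ge m_*$ is large.

\subsection{An auxiliary polynomial}

Let $g^\pm=f^{t'}_{n,n_{j\pm1}}$. Let $G^\pm$ be tame lifts without common factor, of degrees $d^\pm$, and put
$$
u^\pm=u_{G^\pm}/d^\pm,\qquad\alpha^\pm=(g^\pm)^*\om/d^\pm=\om+dd^cu^\pm .
$$
Let $d$ be the degree of $g^+\circ(g^-)^{-1}$. Since $n$ is $T_n$-good,
\begin{equation}\label{eq:degrees}
d^+\ge e^{(\ell-\e)m},\qquad d^-\ge e^{(\ell/2-\e)m},\qquad d\ge e^{-3\e m}d^+d^- .
\end{equation}
Put $K=\lceil7e^{3\e m}\rceil$ and $q=2dd^+d^-$. The next lemma says that $K(\alpha^++\alpha^-)-\om$ has an effective class on a common resolution. Xie \cite{xie} derives inequalities of this type from Siu's criterion. We count dimensions instead, in order to bound the potential.

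\begin{lem}\label{lem:aux}
There is a non-zero tame form $S$ of degree $(2K-1)q$ such that
$$
\gamma:=u_S/q-K(u^++u^-)\le N .
$$
Outside a curve, $dd^c\gamma=\om-K(\alpha^++\alpha^-)$.
\end{lem}

\begin{proof}
Put $k^\pm=Kq/d^\pm$, so that $k^-\ge2d$. Let $\mathcal W$ be the space of forms $P(G^-,G^+)$, where $P$ is bihomogeneous of bidegree $(k^-,k^+)$. These forms have degree $2Kq$.

Let $(y_1,y_2)$ and $(z_1,z_2)$ be the components of $g^-$ and $g^+$ in generic affine coordinates. The map $(y_1,z_1)$ has topological degree $d$, and $y_2$ generates $\C(\P^2)$ over $\C(y_1,z_1)$. So the monomials $y_1^az_1^by_2^i$ with $i<d$ are linearly independent. Therefore
$$
\dim\mathcal W\ge d(k^--d)k^+\ge\frac{K^2q^2d}{2d^+d^-}>3Kq^2 .
$$
Choose a tame linear form $\lambda$, with integer coefficients, which vanishes at no point of indeterminacy of $g^\pm$. Divisibility by $\lambda^q$ imposes at most $q(2Kq+1)\le3Kq^2$ linear conditions. Hence the linear equation
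$$
P(G^-,G^+)=\lambda^qS
$$
has a solution $(P,S)$ with $S\ne0$, which we may take tame.

By Lemma \ref{lem:tame}(1), at each point of the sphere either $|\lambda|\ge e^{-N}$, or both $\norm{G^\pm}\ge e^{-N}$. In either case $|S|\le e^N\norm{G^-}^{k^-}\norm{G^+}^{k^+}$, with a larger $N$. This is the bound on $\gamma$. The formula for $dd^c\gamma$ is immediate.
\end{proof}

\subsection{The weights}

For $n\le k<n+m$, let $\Phi_k=F_{f_{k-1}}\circ\dots\circ F_{f_n}$. Let $J$ be the non-zero tame form $\prod_kh_{f_k}\circ\Phi_k$, computed at the parameter $t'$. Since $q\le2\Lambda^{6m}$, we have
\begin{equation}\label{eq:degSJ}
\deg(SJ)\le\Lambda^{7m}.
\end{equation}
Let $I_j$ be the indeterminacy set of $f^{t_{j+r}}_{n_j,n_{j+r}}$. The number of blow-ups needed to resolve a birational map is subadditive, and it is at most $3\Lambda$ for a generator. So a word of length at most $2rm$ is resolved by at most $b:=6\Lambda rm$ blow-ups. In particular $\#I_j\le b$. Define
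$$
\Gamma_j=\gamma-\sup\gamma+\frac18\Big(u^++u^-+\frac{u_J}{\deg J}+\frac1b\sum_{z\in I_j}\log\dist(\cdot,z)\Big).
$$
Here $\gamma-\sup\gamma$ and all the terms in parentheses are non-positive. Outside a curve,
\begin{equation}\label{eq:ddcGamma}
dd^c\Gamma_j\ge\om/2-K(\alpha^++\alpha^-).
\end{equation}
We pull back these functions and forms to $L$ by $x_n$, without change of notation. Set
$$
\chi_j=\chi_{M_j}(\Gamma_j),\qquad\varphi_j=\chi_0\cdots\chi_{j-1},\qquad a_j=\int\varphi_j^2\,\om_{n_j},\qquad E_j=M_j\,\E(\varphi_j).
$$
Thus $\varphi_0=1$, $a_0=1$ and $E_0=0$. We record three properties of these weights.

\subsubsection*{Support}
On $\supp\chi_j$ we have
\begin{equation}\label{eq:support}
u^\pm\ge-8M,\qquad\dist(x_n,I_j)\ge e^{-8bM},
\end{equation}
and $\log|J(x_n)|\ge-Me^{O(m)}$. Since $|t-t'|\le\exp(-Me^{\kappa m})$, the last bound also holds at the parameter $t$. By our normalizations it gives
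$$
\delta(f_k,x_k)\le Me^{O(m)}\le e^{2T_k}\qquad(n\le k<n+m).
$$
Hence $\supp\varphi_j\subset\K^{n_j}(\f)$. Moreover, if $j\ge r$, then by \eqref{eq:slow} Lemma \ref{lem:shadow} applies to $t'$, with error at most $\exp(-Me^{\kappa m}/2)$. It does so on $\supp\varphi_j$ between the times $n_{j-r}$ and $n_j$, and on $\supp\varphi_{j+1}$ between $n_{j-r}$ and $n_{j+1}$.

\subsubsection*{Energy}
By \eqref{eq:support} and \eqref{E2}, $\int_{\supp\chi_j}\varphi_j^2\alpha^\pm\le4a_j+32E_j$. Then \eqref{E3} and \eqref{eq:ddcGamma} give $M\E(\varphi_{j+1})\le E_j+2K(4a_j+32E_j)$. Hence
\begin{equation}\label{eq:Erec}
E_{j+1}\le e^{5\e m}(a_j+E_j).
\end{equation}

\subsubsection*{The removed set}
Let $Z_j$ be the union of the balls of radius $e^{-M'}$ centered on $I_j$ and of the \emph{tubes} $\{u_p<-M'\}$, where $p$ runs over the irreducible factors of $SJ$. Outside $Z_j$ we have $\Gamma_j\ge-2KM'-N\ge-M/2$. So
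\begin{equation}\label{eq:half}
\chi_j\ge1/2\quad\text{where }x_n\notin Z_j .
\end{equation}

\subsection{Area near a curve}

The following estimate is the heart of the proof. The point is that the factor in front of $a_{j-r}$ does not depend on $r$.

\begin{pro}\label{pro:tube}
Let $j\ge r$, and assume that $E_j\le a_j$ and $E_{j-r}\le a_{j-r}$. Then, with an absolute constant $C$,
$$
\int_{\{x_n\in Z_j\}}\varphi_j^2\,\om_n\le C\Lambda^{7m}e^{12m}a_{j-r}+a_j/4 .
$$
\end{pro}

\begin{proof}
Write $x=x_n$ and $y=x_{n_{j-r}}$. Let $G$ be a tame lift of $f^{t'}_{n,n_{j-r}}$ without common factor. By Lemma \ref{lem:shadow}, \eqref{eq:slow}, and \eqref{eq:support} at step $j-r$, we have on $\supp\varphi_j$
\begin{equation}\label{eq:past}
\dist(y,[G(x)])\le\exp(-Me^{\kappa m}/2),\qquad\dist([G(x)],I_{j-r})\ge\exp(-Me^m).
\end{equation}
By Lemma \ref{lem:ball}, a family of $e^{O(m)}$ balls of radius $\exp(-e^m)$ contributes at most $a_j/8$. This takes care of the balls centered on $I_j$. By Lemma \ref{lem:tame}(2), it also lets us discard from the tube of $p$ the set $\{u_R<-M''\}$, for a bounded number of tame forms $R$ coprime to $p$.

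Fix an irreducible factor $p$ of $SJ$. By Lemma \ref{lem:tame}(3) we may assume that it is tame. Let $G_0$ be a component of $G$ not divisible by $p$. For a form $P$, let $v(P)$ be the multiplicity of $p$ in $P\circ G$.

\medskip
\noindent{\em Step 1: strongly contracted curves.}
Suppose that $[G]$ contracts $\{p=0\}$ to a point $z$. Then $z\in I_{j-r}$. The linear forms vanishing at $z$ are those with $v\ge1$, so they have a tame basis. Let $v_0\ge1$ be the least value of $v$ on them. At points of $\supp\varphi_j$ where $|G_0(x)|\ge e^{-3M''}$, we get from \eqref{eq:past}
\begin{equation}\label{eq:contract}
-Me^m\le\log\dist([G(x)],z)\le v_0u_p(x)+4M'' .
\end{equation}
If $v_0\ge e^{3m}$, this is incompatible with $u_p<-M'$. The tube then meets $x(\supp\varphi_j)$ only within $\{u_{G_0}<-M''\}$, which we discard. From now on we assume that $\{p=0\}$ is not contracted, or that $v_0<e^{3m}$.

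\medskip
\noindent{\em Step 2: a function of low degree in the past.}
Let $D=\lceil e^{4m}\rceil$. We claim that there are tame forms $P_0,P_1$ of the same degree, at most $D$, and an integer $0\le k\le D^2$, such that
$$
P_i\circ G=p^kB_i ,
$$
where $B_0,B_1$ are tame and linearly independent modulo $p$.

If the curve is not contracted, take two coordinates and $k=0$. Otherwise $v$ is the valuation of an exceptional curve obtained by at most $b$ successive blow-ups above $z$. So $v(P)=\sum_iv(\mathfrak m_i)\mu_i$, where $\mathfrak m_i$ is the maximal ideal of the $i$-th center and $\mu_i\le\deg P$ is the multiplicity there of the strict transform of $\{P=0\}$. Since $v(\mathfrak m_i)\le v_0$, every non-zero form of degree $D$ has $v(P)\le bv_0D<D^2/2$. These forms span a space of dimension greater than $D^2/2+1$. Hence some quotient $\{v\ge k\}/\{v>k\}$ has dimension at least $2$. We take $(P_0,B_0)$ and $(P_1,B_1)$ from a tame basis of solutions of $P\circ G=p^kB$. This proves the claim.

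\medskip

Consider the region of $\P^2$ where a given coordinate $X_i$ has the largest modulus. We may assume that $p$ is not proportional to $X_i$, since otherwise the tube misses this region. Put $R=X_iB_0G_0$, which is coprime to $p$, and
$$
w=\varphi_j\,\chi_{2M''}(u_R)\,\chi^*_{M'}(u_p).
$$
Then $w\ge\varphi_j/2$ on the part of the tube where $u_R\ge-M''$. We discard the rest. By \eqref{E3} and \eqref{E4},
\begin{equation}\label{eq:Ew}
\E(w)\le e^{O(m)}a_j/M'' .
\end{equation}
On $\supp w$ we have
\begin{equation}\label{eq:suppw}
u_p(x)\le-M'/2,\qquad|X_i(x)|,\ |B_0(x)|,\ |G_0(x)|\ge e^{-3M''}.
\end{equation}
Let $\xi=X_l/X_i$ be one of the two affine coordinates, evaluated at $x$, and let $\eta=P_1(y)/P_0(y)$. These are meromorphic functions on $L$. Let $\om_\xi$ and $\om_\eta$ be the corresponding pullbacks of the Fubini--Study form of $\P^1$.

\medskip
\noindent{\em Step 3: the area of $\eta$.}
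If $k>0$, then \eqref{eq:contract} gives $u_p\ge-2Me^m$ on $\supp w$. So in all cases $\log|P_0|\ge-Me^{10m}/2$ at the unit vector $G(x)/\norm{G(x)}$. By \eqref{eq:past}, we deduce that on $\supp w$
\begin{equation}\label{eq:eta}
u_{(P_0,P_1)}(y)\ge-Me^{10m},\qquad|\eta-B_1(x)/B_0(x)|\le e^{-M}.
\end{equation}
Apply \eqref{E2} to $u_{(P_0,P_1)}(y)$, with the \emph{earlier} weight $\varphi_{j-r}\ge w$. We obtain
\begin{equation}\label{eq:areaeta}
\int w^2\om_\eta\le4Da_{j-r}+4Me^{10m}\E(\varphi_{j-r})\le e^{12m}a_{j-r}.
\end{equation}

\medskip
\noindent{\em Step 4: the area of $\xi$.}
We use the approximate algebraic relation between $\xi$ and $\eta$, in the spirit of Valiron's lemma in Nevanlinna theory. Let $Q(U,W)$ be the irreducible relation between $X_l/X_i$ and $B_1/B_0$ on $\{p=0\}$, and let $(d_1,d_2)$ be its bidegree. Then $d_2\le\deg p$. Also $1\le d_1\le e^{O(m)}$, because $B_1/B_0$ is not constant on the curve. We may take $Q$ tame, since it is given by the linear equation
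$$
X_i^{d_1}B_0^{d_2}\,Q(X_l/X_i,B_1/B_0)=pA
$$
in $(Q,A)$. By \eqref{eq:suppw} and \eqref{eq:eta}, $|Q(\xi,\eta)|\le e^{-M'/4}$ on $\supp w$.

We give polynomials in $U$ the Euclidean norm of their coefficients. Since $Q$ is irreducible and involves $U$, the coefficients of $Q(\cdot,W)$, viewed as binary forms of degree $d_2$, have no common zero. By Lemma \ref{lem:tame}(1),
$$
e^{-N}\le\norm{Q(\cdot,\eta)}\big/\norm{(1,\eta)}^{d_2}\le e^N .
$$
Write $Q(U,\eta)-Q(\xi,\eta)=(U-\xi)Q_1(U)$. The coefficients of $Q_1$ are holomorphic near $\supp w$. The norm of the product differs from $\norm{(1,\xi)}\norm{Q_1}$ by a factor at most $\exp(e^{O(m)})$. It follows that
$$
u=\log\norm{Q_1}+\log\norm{(1,\xi)}-d_2\log\norm{(1,\eta)}
$$
satisfies $|u|\le N$ near $\supp w$. Moreover $dd^cu\ge\om_\xi-d_2\om_\eta$. By \eqref{E2}, \eqref{eq:Ew} and \eqref{eq:areaeta},
$$
\int w^2\om_\xi\le4d_2\int w^2\om_\eta+8N\E(w)\le4(\deg p)\,e^{12m}a_{j-r}+e^{-\kappa m/2+O(m)}a_j .
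$$

In the region considered, $\om_n$ is bounded by a constant times the sum of the two forms $\om_\xi$. We sum over the three regions and over $p$, using \eqref{eq:degSJ}. The terms in $a_j$ add up to less than $a_j/8$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

Since $\varphi_j\le1$ is supported in $\K^{n_j}(\f)$, it is enough to find $L$ such that for all $j\ge0$
\begin{equation}\label{eq:induction}
a_{j+1}\ge e^{(\ell-5\e)m_j}a_j,\qquad E_{j+1}\le a_{j+1}/16 .
\end{equation}
We argue by induction. By \eqref{eq:Erec}, the second inequality follows from the first one and from $E_j\le a_j/16$.

\medskip
\noindent{\em The first $r$ steps.}
Here $m_*$ is fixed and we let $T_*\to\infty$. The sets $Z_i$, $i<r$, are made of a bounded number of balls and of tubes around curves of bounded degree. Their volume therefore tends to $0$, uniformly in $\f$. There are finitely many words of length at most $2rm_*$. For each of them, $g$, the measure $\om\wedge g^*\om$ is absolutely continuous, and so are its images under the other words. By Crofton's formula, this measure is the average of $g^*\om|_L$ over all lines. Hence for $T_*$ large there is a generic $L$ such that $\bigcup_{i<r}\{x_{n_i}\in Z_i\}$ has $\om_{n_j}$-area at most $1/2$ for all $j\le r$. By \eqref{eq:half},
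$$
4^{-r-1}\deg f_{0,n_j}\le a_j\le\deg f_{0,n_j}\qquad(j\le r).
$$
For $T_*$ large, these degrees are the same at $t$ and at $t(T_*)$. Since $0$ is $T_*$-good, we get $a_{j+1}/a_j\ge4^{-r-1}e^{\ell m_j-2\e m_*}$. This proves \eqref{eq:induction} for $j<r$.

\medskip
\noindent{\em The inductive step.}
Let $j\ge r$, and assume \eqref{eq:induction} for smaller indices. Then $a_{j-r}\le e^{-\ell rm/4}a_j$. By \eqref{eq:r} and Proposition \ref{pro:tube}, the set $\{x_n\in Z_j\}$ contributes at most half of $a_j$. So \eqref{eq:half} gives $\int\varphi_{j+1}^2\om_n\ge a_j/8$.

On $\supp\varphi_{j+1}$, Lemma \ref{lem:shadow} gives $d^\pm\alpha^\pm\le2\om_{n_{j\pm1}}+\om_n$. Applying \eqref{E1} to \eqref{eq:ddcGamma}, we find
$$
\frac{a_j}{16}\le K\int\varphi_{j+1}^2(\alpha^++\alpha^-)+\frac{E_j}2
\le\frac K{d^+}(2a_{j+1}+a_j)+\frac K{d^-}(2a_{j-1}+a_j)+\frac{a_j}{32}.
$$
Now $a_{j-1}\le a_j$, and $K/d^\pm$ is small by \eqref{eq:degrees}. Therefore
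$$
a_{j+1}\ge\frac{d^+}{128K}\,a_j\ge e^{(\ell-5\e)m}a_j ,
$$
which completes the induction.\qed

\section{Entropy}\label{sec:entropy}

\subsection{The area of a Bowen ball}

Yomdin's theorem is not available, because the derivatives along our orbits have no integrable logarithmic bound. The following substitute only needs the logarithm of the depth to be integrable.

\begin{lem}\label{lem:bowen}
There is $\rho>0$ such that the following holds almost surely for $n$ large. Let $L$ be a generic line and $z\in\K^n(\f)$, and put
$$
B=\{x\in L\cap\K^n(\f):\ \dist(x_k,z_k)\le\rho\ \text{ for }0\le k\le n\}.
$$
Then $\int_B\om_n\le e^{\e n}$.
\end{lem}

\begin{proof}
Fix an integer $s$ with $\log50\le\e s/3$, and cut time into windows $[is,(i+1)s)$. Let $\Delta_i$ be the maximum of $e^{2T_k}$ in the $i$-th window, and put $\Theta_i=s\Lambda^s\Delta_i$. Since $T_0$ is integrable, there is $\Delta$ with
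$$
\mathbf E\big(\mathbf 1_{\{\Delta_0>\Delta\}}\log(8\Theta_0)\big)\le\e s/3 .
$$
By compactness, there is $\rho<1/e$ with the following property. If an orbit of length $s$ has depth at most $\Delta$, then the corresponding word is holomorphic on the ball of radius $2\sqrt\rho$ about its first point, and maps it into a ball of radius $1/2$.

We construct weights $\psi_i$ with $\psi_i\ge1$ on $B$, starting from $\psi_0=1$, and we estimate
$$
A_i=\E(\psi_i)+\int\psi_i^2\om_{is}.
$$

If $\Delta_i\le\Delta$, put $\psi_{i+1}=\psi_i\,\chi^*_{\log(1/\rho)}(\log\dist(x_{is},z_{is}))$. By \eqref{E4}, $\E(\psi_{i+1})\le10A_i$. Near $\supp\psi_{i+1}$, the map $x_{(i+1)s}$ takes values in a ball of radius $1/2$, on which $\om$ has a potential with values in $[-1,0]$. By \eqref{E2} with $\beta=0$, we get $A_{i+1}\le5\E(\psi_{i+1})\le50A_i$.

If $\Delta_i>\Delta$, let $\Phi$ be the composition of the lifts in the window, and let $u=\log\norm{\Phi(x_{is})}\le0$. Off its poles, $dd^cu\ge\om_{(i+1)s}-\Lambda^s\om_{is}$. By \eqref{eq:depth}, $u\ge-\Theta_i$ on $B$. Put $\psi_{i+1}=2\psi_i\,\chi_{2\Theta_i}(u)$. By \eqref{E1} and \eqref{E3}, $A_{i+1}\le8\Theta_iA_i$.

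The last, incomplete window is treated in the second way. By the ergodic theorem, $\log\int_B\om_n\le2\e n/3+o(n)$, uniformly in $L$ and $z$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:top}}

Take a maximal $(n,\rho)$-separated subset of $\K^n(\f)$. The corresponding sets $B$ cover $L\cap\K^n(\f)$. So Theorem \ref{thm:growth} and Lemma \ref{lem:bowen} show that, for almost every $\f$ with $T_0=T_*$ and for infinitely many $n$,
\begin{equation}\label{eq:separated}
\K^n(\f)\text{ contains an $(n,\rho)$-separated set with at least $e^{(\ell-6\e)n}$ points.}
\end{equation}
For almost every $\f$, this applies to $\sigma^k\f$ for some $k\ge0$. Move the separated points slightly, so that they become images under $f_{0,k}$ of points whose whole orbit is defined. We get $\htop(\f)\ge\ell-6\e$, and $\e$ is arbitrarily small.

The reverse inequality is Gromov's argument \cite{gromov}, see also \cite{ds}. The closure of the set of orbits $(x_0,\dots,x_n)$ is a surface in $(\P^2)^{n+1}$, of volume at most $\sum_{0\le a,b\le n}\deg f_{a,b}$. By Lelong's inequality, this volume is at least $s_n(\f,\rho)$ times a positive constant which depends only on $\rho$. By Lemma \ref{lem:ld} and the Borel--Cantelli lemma, the sum is almost surely at most $e^{\ell n+o(n)}$.\qed

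\subsection{Proof of Theorem \ref{theo:measure}}

We use the variational principle of \cite{kifer}. Let $\K(\f)$ be a measurable family of non-empty compact subsets of a compact metric space, with measurably varying continuous maps $\K(\f)\to\K(\sigma\f)$. Then the supremum of the fiber entropies of its invariant measures equals its topological entropy. Over an ergodic base, the latter can be computed from separated sets, either almost surely or after averaging their log-cardinality.

Apply this first to the shift on the closure in $(\P^2)^\N$ of the set of orbits. By Theorem \ref{theo:top}, every invariant measure has fiber entropy at most $\ell$.

For the converse, put $\K(\f)=\bigcap_n\K^n(\f)$. The map $f_0$ sends $\K(\f)$ continuously into $\K(\sigma\f)$. This set is non-empty when $T_0=T_*$, hence almost surely. The depth is finite on it. So it remains to see that this family has entropy at least $\ell-6\e$.

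Fix $k\ge s\ge1$. Let $\mathcal N_{s,k}(\f)$ be the least number of open sets, of diameter at most $\rho$ for the distance $\max_{0\le i\le s}\dist(x_i,y_i)$, which cover $\K^k(\f)$. It is at most $C^{s+1}$, where $C=C(\rho)$. An $(n,\rho)$-separated subset of $\K^n(\f)$ has at most
$$
C^{k+s+1}\prod_{0\le is\le n-k}\mathcal N_{s,k}(\sigma^{is}\f)
$$
points. By \eqref{eq:separated} and the ergodic theorem, $\mathbf E\log\mathcal N_{s,k}\ge(\ell-6\e)s$. As $k\to\infty$, compactness shows that $\mathcal N_{s,k}(\f)$ decreases to the same covering number for $\K(\f)$. This number is at most the size of a maximal $(s,\rho/3)$-separated subset of $\K(\f)$. We conclude by letting $s\to\infty$.\qed

\section{Examples}\label{sec:examples}

\subsection{Rational surfaces}

Let $X$ be a smooth projective rational surface, and identify $\Bir(X)$ with $\Bir(\P^2)$. Choose $\mathcal C$ so that $\P^2\setminus\mathcal C$ is identified with an open subset of $X$. The measures of Theorem \ref{theo:measure} lift to $X$ with the same fiber entropy. The upper bound holds on $X$ with the same proof, since degrees change by bounded factors. So for every finitely supported non-elementary law on $\Bir(X)$, the supremum of the fiber entropies is $\ell$.

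\subsection{A stationary sequence without entropy}

We now prove Theorem \ref{theo:example}. Liouville rotations were used by Favre \cite{favre} and Buff \cite{buff} to produce birational maps with singular behavior. Here they provide near relations. Let
$$
H(x,y)=(y,y^2-x),\qquad R=\begin{pmatrix}\cos2\pi\theta&-\sin2\pi\theta\\ \sin2\pi\theta&\cos2\pi\theta\end{pmatrix}.
$$
Each of $H^{\pm1}$ contracts the line at infinity to one of the points $[1:0:0]$, $[0:1:0]$, and is indeterminate only at the other. If $\theta$ is irrational, no non-zero power of $R$ sends one of these two points to one of them. Hence a word with $k$ letters $H^{\pm1}$, any two successive ones being separated by a non-zero power of $R$, has degree $2^k$. For the same reason $H$ and $RHR^{-1}$ play ping-pong, so the uniform measure on $\{H^{\pm1},R^{\pm1}\}$ is non-elementary.

\subsubsection*{Construction}
We define words $U_j$, reduced fractions $p_j/q_j$, and nested compact intervals $\mathcal I_j$. Start from $U_1=H$ and $p_1/q_1=0/1$. Given $U_j$ and $p_j/q_j$, put
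$$
W_j=U_jR^{q_j}U_j^{-1}R^{q_j}.
$$
This word represents the identity when $\theta=p_j/q_j$. Let $B(s)$ be the closed ball of radius $s$ about $0$ in $\C^2$. We make the following choices in turn.
\begin{enumerate}
\item Choose $s_j$ such that, for every $\theta$, an orbit along $W_j^{\pm1}$ which meets $B(j)$ starts in $B(s_j)$.
\item Cover $B(s_j+1)$ by finitely many subsets whose successive images along $W_j^{\pm1}$ have diameter at most $1/j$, for every $\theta$. Choose an integer $K_j\ge j$ such that there are at most $e^{K_j/j}$ of them.
\item For $\theta$ near $p_j/q_j$ and $|k|\le K_j$, the maps $W_j^k$ are close to the identity on $B(s_j+1)$. So we can choose $\mathcal I_j$ around $p_j/q_j$ such that the following holds for $\theta\in\mathcal I_j$. An orbit along $W_j^{\pm K_j}$ which meets $B(j)$ starts in $B(s_j+1)$, and the images of the above subsets along $W_j^{\pm K_j}$ have diameter at most $2/j$. We also require that $\mathcal I_j$ contain no other fraction with denominator at most $q_j$.
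\item Choose $p_{j+1}/q_{j+1}\ne p_j/q_j$ in the interior of $\mathcal I_j$. Let $U_{j+1}$ be a power of $W_j^{K_j}$ of length at least $2^jq_{j+1}$.
\end{enumerate}
Let $\theta\in\bigcap\mathcal I_j$. It is irrational. Let $Y$ be the subshift of sequences all of whose finite subwords occur in some $U_j$.

\subsubsection*{Degrees}
By induction, successive letters $H^{\pm1}$ in $U_j$ are separated by rotations with total exponent $\pm q_i$ for some $i$. From $U_j$ to $U_{j+1}$, the proportion of letters $H^{\pm1}$ is divided by $1+q_j/\mathrm{length}(U_j)$. So this proportion is bounded below. Averaging along the words $U_j$ and taking an ergodic component, we get an ergodic measure on $Y$ for which these letters have positive frequency. Its exponent $\ell$ is this frequency times $\log2$, so $\ell>0$.

\subsubsection*{Entropy}
The four maps extend to homeomorphisms of the sphere $\C^2\cup\{\infty\}$, and $R$ is an isometry. Fix $j$. Every sequence in $Y$ is a concatenation of blocks $W_j^{\pm K_j}$ and letters $R^{\pm1}$. Group each block with the rotations which follow it. Such a group has length at least $K_j$. Along it, an orbit either stays outside $B(j)$, or is determined up to $2/j$ by one of $e^{K_j/j}$ choices.

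The complement of $B(j)$ has spherical diameter at most $C/j$. Hence the number of $(n,C'/j)$-separated orbits on the sphere is at most $C_je^{2n/j}$, uniformly on $Y$, where $C'$ is an absolute constant. The topological entropy on the sphere is therefore zero. By the variational principle, invariant measures on $Y\times\C^2$ have zero fiber entropy. For an invariant measure carried by the line at infinity, the point $x$ is a function of the past of $\f$, since $H^{\pm1}$ contracts this line. Its fiber entropy is zero as well. Theorem \ref{theo:example} follows.\qed

\end{document}
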